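\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\A{\mathcal A}\def\U{\mathcal U}\def\K{\mathcal K}\def\H{\mathcal H}
\def\D{\mathcal D}\def\RR{\mathcal R}\def\O{\mathcal O}\def\P{\mathcal P}
\def\F{\mathcal F}\def\G{\mathcal G}\def\J{\mathcal J}\def\T{\mathbb T}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\k{\Bbbk}
\def\e{\mathbf e}\def\n{\mathbf n}\def\m{\mathfrak m}
\def\la{\langle}\def\ra{\rangle}\def\Gr{\operatorname{Gr}}

\begin{document}

\title{Quantum cluster algebras of Coxeter--Toda flows in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman, Shapiro and Vainshtein proved that the regular functions on the space of rational functions that carries the Coxeter--Toda flows of $GL_n$ form a cluster algebra. We extend this theorem to all Lie types and quantize it. For every Cartan matrix of finite type, each of the two associated quantum cluster algebras of $Q$-system type coincides with its upper cluster algebra and with a spherical nil double affine Hecke algebra. At $q=1$ it is the ring of regular functions on a smooth affine variety, which for $GL_n$ is the space above.

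As an application, we prove the conjecture of Cautis and Williams that, in every type, equivariant perverse coherent sheaves on the affine Grassmannian give a monoidal categorification of a cluster algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $\RR_n$ be the space of fractions $\mathsf Q/\mathsf P$ of coprime polynomials, where $\mathsf P$ is monic of degree $n$, $\deg\mathsf Q<n$ and $\mathsf P(0)\ne0$. Through the Weyl function, this space carries all Coxeter--Toda lattices of $GL_n$ at once. Gekhtman, Shapiro and Vainshtein \cite[Theorem 5.1]{GSV} proved that the Hankel determinants attached to different pairs of Coxeter elements form clusters of a single cluster algebra. They also proved that this algebra, with stable variables inverted, is the ring of regular functions on $\RR_n$. B\"acklund--Darboux transformations thereby become sequences of mutations.

The exchange matrix of \cite{GSV} has two analogues for each Cartan matrix $C$ of finite type:
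\begin{equation}\label{B}
\begin{pmatrix}C^*-C&-C^*\\ C&0\end{pmatrix},\qquad C^*=C\quad\text{or}\quad C^*=C^T.
\end{equation}
The first governs Coxeter--Toda systems on simple Lie groups \cite{W}, and the second the untwisted $Q$-systems \cite{DK}. Lin \cite{Lin} extended the B\"acklund--Darboux transformations to all simple groups. As far as we know, the cluster algebras themselves have been identified only in type $A$. The proof in \cite{GSV} solves a linear recursion whose determinant is a unit, and this step has no evident counterpart in type $E_8$, say.

Our goal is to identify these algebras, and their quantizations, in every type. Let $\A$ and $\U$ be the quantum cluster algebra and upper cluster algebra of either matrix \eqref{B}. Let $\K$ be the corresponding spherical nil double affine Hecke algebra, a ring of $q$-difference operators. We prove that

(i) $\A=\U=\K$, without inverting any integer or any polynomial in $q$ other than $q$ itself (Theorem \ref{main});

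(ii) at $q=1$ the cluster algebra is the ring of regular functions on a smooth affine variety $\RR$, and $\RR=\RR_n$ for $GL_n$ (Theorem \ref{classical});

(iii) for $C^*=C^T$ the algebra $\A$ is the Grothendieck ring of the coherent Satake category, and all cluster monomials are classes of simple objects (Theorem \ref{satake}).

The proof of $\A=\K$ draws on two ideas from elsewhere. One is Muller's method of freezing variables \cite{Mu}. The other is the argument of Levasseur and Stafford \cite{LS}, in which a subring is shown to be the whole ring because it contains a two-sided ideal. What makes them applicable here are two short lemmas on Demazure operators and the Darboux transformation, Lemmas \ref{finite} and \ref{unit}.

Let us comment on earlier work. For $GL_n$, the link between $\RR_n$ and the affine Grassmannian goes back to \cite{BFM,FKRD}, and the realization of cluster variables by difference operators to \cite{DK2}. Cautis and Williams proved (i) and (iii) for $GL_n$ and conjectured the categorification in other types \cite[Conjecture 1.10]{CW}. Dumanski \cite{Du} constructed the exact sequences for the $Q$-system relations in simply laced types. Kato \cite{Ka} embedded the equivariant $K$-theory of the affine Grassmannian into a quantum torus by means of semi-infinite flags. Our inclusion $\K\subset\T$ is a version of his result, with a different proof. Cluster structures on Coulomb branches of quiver gauge theories, whose gauge groups are of type $A$, are studied in \cite{SS,Liu}.

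The paper is organized as follows. Section 2 fixes notation and defines the initial seed. In Section 3 we realize this seed by difference operators. In Section 4 we solve the inverse problem of expressing elements of $\K$ through the initial cluster, and obtain $\K=\U$. Section 5 contains the main theorem. Sections 6 and 7 treat the classical limit and the categorification.

\section{Preliminaries}

\subsection{Quantum cluster algebras}\label{qca}
The ground ring is $\k=\Z[\sqrt{-1}][q^c:c\in\Q]$, and $\doteq$ means equality up to a unit of $\k$. Let $\Gamma$ be a lattice with a nondegenerate skew-symmetric rational form $\Lambda$. The quantum torus $\T$ has a basis $X^g$, $g\in\Gamma$, with $X^gX^{g'}=q^{\Lambda(g,g')/2}X^{g+g'}$.

A \emph{seed} consists of a basis $(g_k)$ of $\Gamma$, whose indices are declared mutable or stable, and of \emph{exchange vectors} $b_k\in\Gamma$ for mutable $k$, such that $\Lambda(b_k,g_l)=d_k\delta_{kl}$ with $d_k>0$. The coordinates of $b_k$ form the $k$th column of the exchange matrix. Mutation preserves the numbers $d_l$ and replaces $X_k=X^{g_k}$ by
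\[
\bar X_k=X^{-g_k+[b_k]_+}+X^{-g_k+[-b_k]_+},
\]
where $[\,\cdot\,]_+$ keeps the positive coordinates. The algebra $\A$ is generated by all cluster variables, the stable variables and the inverses of the latter. The algebra $\U$ is the intersection of the tori of all seeds. We use the following results of \cite[\S\S5--7]{BZ}.

(A1) $\A\subset\U$, and $\U$ is the intersection of the tori of any one seed and of its neighbors.

(A2) An element $f\in\T$ lies in the torus adjacent in direction $k$ if and only if, for each $n>0$, its part of degree $-n$ in $X_k$ equals $p\bar X_k^n$ with $p$ Laurent in the other variables.

(A3) If the mutable part of the exchange matrix is acyclic, then $\U$ is generated by the $X_k$, the $\bar X_k$ and the inverses of the stable variables.

(A4) The anti-involution that inverts $q$ and fixes all $X^g$ fixes every cluster variable.

The power $\bar X_k^n$ is a monomial times a monic polynomial of degree $n$ in $X^{b_k}$ with invertible constant term. Hence (A2) has two consequences. First, if $f\in\T$ and $cf\in\U$ with $0\ne c\in\k$, then $f\in\U$. Second,

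(A5) if $f\in\U$ has a term of degree $-n<0$ in a mutable $X_k$, then $f$ has two terms whose exponents differ by $n'b_k$ with $n'\ge n$.

If the initial variables are multiplied by stable monomials and the vectors $b_k$ are kept, then, by induction on mutations, every cluster variable changes by a stable monomial only. Finally, $\k$ is free over each ring $\Z[q^{\pm1/N}]$. So the equality $\A=\U$ over $\k$ implies the same equality over any such ring over which $\T$ is defined.

\subsection{Root data}
Let $\Phi$ be a reduced root system in a rational vector space $V$, which it need not span. Denote its simple roots by $\alpha_i$, $i\in I$, its Weyl group by $W$, and the half-sum of positive roots by $\rho$. Fix positive rational numbers $r_\alpha$ that, on each irreducible component of $\Phi$, are either constant or proportional to the squared length of $\alpha$. Put $r_i=r_{\alpha_i}$ and $\beta_i=r_i\alpha_i^\vee$. For $\mu\in V$ and $\lambda\in V^*$ put
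\[
\mu_i=\la\mu,\alpha_i^\vee\ra,\qquad \lambda_\alpha=\la\alpha,\lambda\ra/r_\alpha,\qquad\lambda_i=\lambda_{\alpha_i}.
\]
A \emph{datum} consists of the above and of full lattices $P\subset V$, $M\subset V^*$, containing all $\alpha_i$ and all $\beta_i$ respectively, that are mapped onto $\Z^I$ by $\mu\mapsto(\mu_i)$ and $\lambda\mapsto(\lambda_i)$. Choose lifts $\omega_i\in P$ and $\varpi_i\in M$ of the unit vectors. The datum is \emph{simple} if $\Phi$ is irreducible and spans $V$.

We call $\lambda\in M$ dominant if all $\lambda_i\ge0$, and write $\nu\le\lambda$ if $\lambda-\nu\in\sum\Z_{\ge0}\beta_i$. The stabilizer of $\lambda$ in $W$ is $W_\lambda$.

There are two main examples. Let $G$ be a connected reductive group with simply connected derived group. Its \emph{Toda datum} has $P=M$ equal to the character lattice, $V^*$ identified with $V$ by an invariant inner product, and $r_\alpha=(\alpha,\alpha)/2$. If the center of $G$ is connected, its \emph{Satake datum} has $P$ and $M$ equal to the character and cocharacter lattices, and $r_\alpha=1$.

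The \emph{initial seed} of a datum lives on $\Gamma=P\oplus M$ with the form
\[
\Lambda((\mu,\lambda),(\mu',\lambda'))=\la\mu',\lambda\ra-\la\mu,\lambda'\ra .
\]
Its stable vectors are a basis of $P^W\oplus M^W$. For each $i\in I$ it has two mutable vectors,
\begin{equation}\label{seed}
(0,\varpi_i)\ \text{ with }\ b=(-\alpha_i,\beta_i),\qquad(-\omega_i,\varpi_i)\ \text{ with }\ b=(0,-\beta_i),
\end{equation}
and $d=r_i$ for both. The mutable part of the exchange matrix is \eqref{B}, with $C_{ji}=(\alpha_i)_j$ and $C^*_{ji}=(\beta_i)_j$. Toda data give $C^*=C$, and Satake data give $C^*=C^T$. Declaring both vectors attached to $j$ stable gives the initial seed of the datum with simple roots $I\setminus\{j\}$ and the same lattices.

\subsection{Demazure operators}
Let $R=\k[P]$, with basis $e^\mu$, and let $F$ be its field of fractions. The group $\widetilde W=M\rtimes W$ acts on $F$, with translations acting by $t_\lambda(e^\mu)=q^{\la\mu,\lambda\ra}e^\mu$. The affine roots are $\alpha+nr_\alpha\delta$, $n\in\Z$, where $e^\delta=q^{-1}$. For each simple affine root $\alpha_j$ put
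\[
D_j=\frac1{1-e^{-\alpha_j}}+\frac1{1-e^{\alpha_j}}s_j\in F\rtimes\widetilde W .
\]
These elements are idempotents, satisfy the braid relations, and obey
\begin{equation}\label{leib}
D_je^\mu=e^{s_j\mu}D_j+\frac{e^\mu-e^{s_j\mu}}{1-e^{-\alpha_j}}.
\end{equation}
Reduced words define $D_w$ for all $w\in\widetilde W$, with $D_w=w$ in length zero; see \cite{KK}. The $D_w$ span a $\k$-algebra $\H_0$, and $\H=R\H_0=\H_0R$ is the nil double affine Hecke algebra. It contains $\widetilde W$. For the longest element $w_0\in W$ put
\[
\e=D_{w_0}=\sum_{w\in W}w\cdot\prod_{\alpha>0}(1-e^{-\alpha})^{-1},\qquad \K=\e\H\e .
\]

We recall some standard facts about a dominant $\lambda$ \cite[Chapter 2]{Mac}. The positive affine roots made negative by $t_\lambda^{-1}$ are
\begin{equation}\label{inv}
-\alpha+nr_\alpha\delta,\qquad\alpha>0,\quad1\le n\le\lambda_\alpha .
\end{equation}
Lengths add in $wt_\lambda$ for $w\in W$, and in $t_\lambda t_{\lambda'}$ for dominant $\lambda'$. The double cosets $Wv W$ with $v\le t_\lambda$ contain only translations $t_\nu$ with $\nu\le\lambda$. The elements $Y^\lambda=D_{t_\lambda}$ satisfy $Y^\lambda Y^{\lambda'}=Y^{\lambda+\lambda'}$ and, for $j\in I$,
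\begin{equation}\label{YD}
Y^\lambda D_j=Y^\lambda\ \text{ if }\lambda_j>0,\qquad Y^\lambda D_j=D_jY^\lambda\ \text{ if }\lambda_j=0 .
\end{equation}
Hence $Y^\lambda\e=D_{w_\lambda}Y^\lambda$, where $w_\lambda$ is longest in $W_\lambda$. Since $D_w\e$ depends only on the coset $wW$, we have
\begin{equation}\label{coset}
D_w\e=D_uY^\lambda\e\qquad\text{if }wW=ut_\lambda W,\ u\in W,\ \lambda\text{ dominant}.
\end{equation}

\section{Difference operators}

\subsection{}
Each $f\in\K$ can be written uniquely as $\sum_\nu f_\nu t_\nu\e$ with $f_\nu\in F$. The map $f\mapsto\sum f_\nu t_\nu$ embeds the ring $\K$ into the $W$-invariants of $\D=F\rtimes M$. Let $\widehat\D$ be the ring of formal sums $\sum f_\nu t_\nu$ supported in a finite union of sets $\{\nu\le\lambda\}$. It is a domain. A term is \emph{leading} if its $\nu$ is maximal in the support, and ``$+\cdots$'' stands for terms with strictly smaller $\nu$. An element with a single leading term is invertible in $\widehat\D$.

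For dominant $\lambda$ and $p\in R^{W_\lambda}$ put
\[
[p,\lambda]=\e pY^\lambda,\qquad x^\lambda=[1,\lambda].
\]
By \eqref{YD}, these elements lie in $\K$, and $[p,\lambda]x^{\lambda'}=[p,\lambda+\lambda']$. For a $W$-invariant convex set $S\subset V$, let $R_S$ be the span of the $e^\mu$ with $\mu\in S\cap P$, and put $\K_S=\e R_S\H_0\e$.

\begin{lemma}\label{basis}
{\rm(i)} $[p,\lambda]=p\,c_\lambda t_\lambda+\cdots$, where
\begin{equation}\label{c}
c_\lambda=\prod_{\alpha>0}\prod_{n=0}^{\lambda_\alpha-1}(1-q^{-nr_\alpha}e^{-\alpha})^{-1}.
\end{equation}

{\rm(ii)} $\K_S=\bigoplus_\lambda[R_S^{W_\lambda},\lambda]$, and $\K_S$ is stable under left and right multiplication by $x^\lambda$ for dominant $\lambda$.
\end{lemma}

\begin{proof}
(i) Only $t_\nu$ with $\nu\le\lambda$ occur, by the facts recalled above. By \eqref{inv}, the coefficient of $t_\lambda$ in $Y^\lambda$ is $\prod_{\alpha>0}\prod_{n=1}^{\lambda_\alpha}(1-q^{-nr_\alpha}e^{-\alpha})^{-1}$. No other element of $Wt_\lambda$ occurs in $Y^\lambda$. It remains to compare the coefficients of the group element $t_\lambda$ in $\e pY^\lambda=\sum f_\nu t_\nu\e$.

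(ii) For $j\in I$ we have $\e pD_j=\e D_j(p)$, and the operator $D_j$ preserves $R_S$. By \eqref{coset}, for $p\in R_S$ we get $\e pD_w\e=\e pD_uD_{w_\lambda}Y^\lambda\in[R_S^{W_\lambda},\lambda]$. The sum is direct by (i). Finally, $\H_0R_S=R_S\H_0$ by \eqref{leib}, which gives the stability.
\end{proof}

In $\widehat\D$ the elements $x^\nu$ are now defined for all $\nu\in M$. We have $x^\nu=c_\nu t_\nu+\cdots$, with the usual convention for products of negative length in \eqref{c}. We write leading terms as $px^\nu$. Lemma \ref{basis} gives the following property:
\begin{equation}\label{P}
\text{if $px^\nu$ is a leading term of $f\in\K_S$, then $\nu$ is dominant and $p\in R_S^{W_\nu}$.}
\end{equation}

\subsection{}
Put $x_i=x^{\varpi_i}$ and $y_i=[e^{-\omega_i},\varpi_i]$.

\begin{proposition}\label{comm}
One has $x^\lambda y_i=q^{-\la\omega_i,\lambda\ra}y_ix^\lambda$ and $y_iy_j\doteq y_jy_i$.
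\end{proposition}

\begin{proof}
Choose an injective $\Q$-linear map $\xi:V\to\mathbb R$ with all $\xi(\alpha_i)>0$. Define a degree on $F$ by $\deg e^\mu=\xi(\mu)$, the degree of a Laurent polynomial being the largest degree of its terms. The degree of an element of $F\rtimes\widetilde W$ is the largest degree of its left coefficients. Since $\deg(1-q^ce^\alpha)^{-1}\le0$ for all roots $\alpha$, right multiplication by $\H_0$ does not raise the degree. Neither does the passage from $f\in\K$ to its difference operator.

Let $\lambda$ be dominant. Expanding $Y^\lambda$ along a reduced word and using \eqref{inv}, we find $\deg(Y^\lambda-t_\lambda)<0$. The coefficient of $w$ in $\e e^\mu$ has degree $\xi(w(\mu+\rho)-\rho)$. For $\mu=0$ this gives $\deg(\e-1)<0$. For $\mu=-\omega_i$ the weight $\mu+\rho$ is dominant, so $\deg\e e^{-\omega_i}\le\xi(-\omega_i)$. Therefore, in $\D$,
\[
\deg(x^\lambda-t_\lambda)<0,\qquad\deg y_i\le\xi(-\omega_i).
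\]
As $\xi$ is injective, $f=x^\lambda y_i-q^{-\la\omega_i,\lambda\ra}y_ix^\lambda$ has degree less than $\xi(-\omega_i)$. On the other hand, $f\in\K_S$ for the convex hull $S$ of $-W\omega_i$, and the minimum of $\xi$ on $S$ is $\xi(-\omega_i)$. By \eqref{P} and $\deg c_\nu=0$, a leading term of $f$ would have degree at least $\xi(-\omega_i)$. Hence $f=0$.

For $i\ne j$ choose $c$ so that the term at $\varpi_i+\varpi_j$ cancels in $f'=y_iy_j-q^cy_jy_i$. By the relation just proved, a leading term of $f'$ is a multiple of $e^{-\omega_i-\omega_j}x^\nu$, with $\nu<\varpi_i+\varpi_j$. By \eqref{P}, $\nu$ is dominant and $\nu_i,\nu_j>0$. Then $\nu-\varpi_i-\varpi_j$ is dominant and less than $0$, which is impossible. Hence $f'=0$.
\end{proof}

Define $L^\mu\in\widehat\D$, multiplicatively in $\mu\in P$, by $L^{-\omega_i}=y_ix_i^{-1}$ and $L^\mu=e^\mu$ for $\mu\in P^W$. These elements commute up to units, and $L^\mu=e^\mu+\cdots$, so they commute. Moreover, $x^\lambda L^\mu=q^{\la\mu,\lambda\ra}L^\mu x^\lambda$. We identify $\T$ with their span by
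\begin{equation}\label{X}
X^{(\mu,\lambda)}=\epsilon(\lambda)\,q^{\la\mu,\lambda\ra/2}L^\mu x^\lambda,\qquad
\epsilon(\lambda)=(\sqrt{-1})^{\sum_{\alpha>0}\lambda_\alpha}\,q^{\la\rho,\lambda\ra/2}.
\end{equation}
Note that $\epsilon(\beta_i)=-q^{r_i/2}$. Up to units, $x_i$ and $y_i$ are the two mutable variables \eqref{seed}. The stable variables and their inverses lie in $\K$.

\section{Inverse problem}

\subsection{}
In this section we prove the following statement.

\begin{theorem}\label{upper}
For every datum, $\K=\U$.
\end{theorem}

We first expand elements of $\K$ into series in the initial cluster. We then show that these series obey the conditions (A2), and deduce that they terminate.

\begin{lemma}\label{series}
Every $f\in\K$ is the sum in $\widehat\D$ of a unique series $\sum_\nu p_\nu(L)x^\nu$ with $p_\nu\in R$. If $f\in\K_S$, then all $p_\nu$ lie in $R_S$.
\end{lemma}

\begin{proof}
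For $g\in\T$ there is a monomial $z$ with $(f-g)z\in\K$. So the leading terms of $f-g$ have coefficients in $R$, and can be removed by changing $g$. Removing at each step the terms with the largest value of $\la\rho,\nu\ra$ produces the series.

Suppose that $L^\mu x^\nu$ occurs in it. Only finitely many $L^{\mu'}x^{\nu'}$ with $\nu'\ge\nu$ occur. For each of them with $\mu'\ne\mu$, apply the operation $f\mapsto x^\lambda f-q^{\la\mu',\lambda\ra}fx^\lambda$, where $\lambda$ is dominant and $\la\mu-\mu',\lambda\ra\ne0$. The result lies in $\K_S$ and has a leading term proportional to $e^\mu x^{\nu''}$. By \eqref{P}, $\mu\in S$.
\end{proof}

\subsection{}
Fix $i\in I$. Let $\U_i$ be the upper cluster algebra in which only $x_i$ and $y_i$ are mutable. By (A1), $\U=\bigcap_i\U_i$. The stable torus $\T_i$ of $\U_i$ is spanned by the $L^\mu x^\nu$ with $\mu_i=\nu_i=0$. Put
\[
\bar y_i=(1-x^{-\beta_i})L^{\omega_i}x_i,\qquad\chi_i=(1-x^{-\beta_i})L^{\omega_i}+L^{\omega_i-\alpha_i}.
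\]
By \eqref{X}, $\bar y_i$ is the mutation of $y_i$ up to a unit and a stable factor, and
\[
\chi_i=X^{(\omega_i,0)}+X^{(\omega_i,-\beta_i)}+X^{(\omega_i-\alpha_i,0)}.
\]
Denoting the mutation of $x_i$ by $\bar x_i$, we get
\begin{equation}\label{rel}
\begin{gathered}
\bar y_iy_i=q^{-\la\omega_i,\varpi_i\ra}(x_i^2-x^{2\varpi_i-\beta_i}),\\
\chi_ix_i=\bar y_i+L^{2\omega_i-\alpha_i}y_i,\qquad\chi_iy_i\doteq x_i+z\bar x_i,
\end{gathered}
\end{equation}
where $z$ is a unit of $\T_i$. The last two relations show that $\chi_i\in\U_i$. Together with (A3), they show that $\U_i$ is generated by $\T_i$, $x_i$, $y_i$ and $\chi_i$.

Put $\eta=\sum_{j\ne i}\omega_j$ and call $\la\eta,\nu\ra$ the \emph{height} of $\nu$. A \emph{layer} of a series, either in the $t_\nu$ or in the $L^\mu x^\nu$, is the sum of its terms of a given height. For a monomial $z\in\T$, let $\pi(z)$ be the top layer of $z$ as a series in the $t_\nu$. This extends to a ring homomorphism on series in the $L^\mu x^\nu$. It preserves leading terms and is therefore injective. It takes the top layer of the series of $f\in\K$ to the top layer of the difference operator $f$.

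\begin{lemma}\label{layers}
{\rm(i)} $\pi(\U_i)$ consists of $s_i$-invariant elements of $\D$.

{\rm(ii)} Every layer of the series of any $f\in\K$ belongs to $\U_i$.
\end{lemma}

\begin{proof}
Let $\Theta^\nu$ be $c_\nu t_\nu$ with the factors for $\alpha=\alpha_i$ omitted from \eqref{c}. Then $\Theta^\nu\Theta^{\nu'}=\Theta^{\nu+\nu'}$ and $s_i\Theta^\nu s_i=\Theta^{s_i\nu}$. With $u=e^{-\alpha_i}$ put
\[
A_+=\frac1{1-u}\Theta^{\varpi_i},\qquad A_-=\frac1{1-u^{-1}}\Theta^{\varpi_i-\beta_i},\qquad Q_k=e^{k\omega_i}(A_++u^kA_-).
\]
Each $Q_k$ is $s_i$-invariant. The top layer of $[p,\lambda]$ is $s_i$-invariant and supported on $\lambda-\Z_{\ge0}\beta_i$. Write $p=p_0+p_1e^{-\omega_i}$ with $p_0,p_1\in R^{s_i}$. By Lemma \ref{basis}(i), this layer equals
\begin{equation}\label{top}
p\,\Theta^\lambda\ \text{ if }\lambda_i=0,\qquad(p_0Q_0+p_1Q_{-1})\Theta^{\lambda-\varpi_i}\ \text{ if }\lambda_i=1 .
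\end{equation}
In particular, $\pi(x_i)=Q_0$, $\pi(y_i)=Q_{-1}$, and $\pi(L^\mu x^\nu)=e^\mu\Theta^\nu$ when $\mu_i=\nu_i=0$. Since $A_\pm u=q^{\mp r_i}uA_\pm$, we have
\[
q^{\la\omega_i,\varpi_i\ra}Q_1Q_{-1}-Q_0^2=(q^{r_i}u^{-1}-1)A_+A_-+(q^{r_i}u-1)A_-A_+=-\Theta^{2\varpi_i-\beta_i}.
\]
Clearly also $(e^{\omega_i}+e^{\omega_i-\alpha_i})Q_0=Q_1+e^{2\omega_i-\alpha_i}Q_{-1}$. Comparison with \eqref{rel} gives
\[
\pi(\bar y_i)=Q_1,\qquad\pi(\chi_i)=e^{\omega_i}+e^{\omega_i-\alpha_i}.
\]
This proves (i). It also shows that $R^{s_i}\subset\pi(\U_i)$.

Now \eqref{top} shows that the top layer of $[p,\lambda]$ lies in $\U_i$ if $\lambda_i\le1$. Right multiplication by powers of $x_i$ extends this to all $\lambda$. By Lemma \ref{basis}(ii), the top layer of every element of $\K$ lies in $\U_i$.

Let $\K'$ be the set of series $f$ such that $zfz'\in\K$ for some monomials $z,z'\in\T_i$. It is a $\T_i$-bimodule, and the top layers of its elements also lie in $\U_i$. Conjugation by $L^\eta\in\T_i$ multiplies the layer of height $h$ by $q^{-h}$. A suitable polynomial in this conjugation kills the finitely many layers of $f$ above a given one. Thus a nonzero scalar multiple of the given layer lies in $\U_i$, and hence so does the layer itself.
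\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $f\in\K$. Then $f\in\K_S$ for a bounded $S$, so only finitely many $L^\mu$ occur in its series. The degree of $L^\mu x^\nu$ in the cluster variable $x_i$ is $\nu_i+\mu_i$, and the exchange vector of $x_i$ is $(-\alpha_i,\beta_i)$. By Lemma \ref{layers}(ii) and (A5), these degrees are bounded below. So all $\nu_i$ are bounded below on the support, which lies in a finite union of sets $\{\nu\le\lambda\}$. Hence the series is finite. By Lemma \ref{layers}(ii), $f\in\bigcap\U_i=\U$.

Conversely, let $px^\nu$ be a leading term of $f\in\U$. For each $i$, it is also a leading term of the $s_i$-invariant operator $\pi(f)$. Hence $\nu_i\ge0$, and $s_ip=p$ if $\nu_i=0$. We may therefore subtract $[p,\nu]\in\K\subset\U$ and repeat. Only finitely many dominant elements lie below a given one, so the process ends and $f\in\K$.
\end{proof}

\section{Cluster algebra}

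\subsection{}
We begin with some notation for a simple datum. There is one additional simple affine root $\alpha_0=-\theta+r_\theta\delta$, where $\theta/r_\theta$ is the highest of the vectors $\alpha/r_\alpha$. The corresponding reflection is $s_0=t_{r_\theta\theta^\vee}s_\theta$.

Let $\iota:V^*\to V$ be the $W$-equivariant map with $\iota(r_\theta\theta^\vee)=\theta$. Then $\iota\beta_i=m_i\alpha_i$ and $\iota\varpi_i=m_i\omega_i$ with $m_i\in\{1,2,3\}$. For Toda data all $m_i$ equal $1$. Define an automorphism $\tau$ of $F\rtimes\widetilde W$, identical on $F\rtimes W$, by
\[
\tau(t_\lambda)=q^{\la\iota\lambda,\lambda\ra/2}e^{\iota\lambda}t_\lambda .
\]
Then $\tau(s_0)=e^{-\alpha_0}s_0$, and consequently
\begin{equation}\label{tauD}
\tau(D_0)=1+e^{-\alpha_0}D_0,\qquad e^\mu D_0e^{-\mu}=\tau^{\la\mu,\theta^\vee\ra}(D_0)\quad(\mu\in P).
\end{equation}
So $\tau$ is an automorphism of $\H$ and of $\K$. We call it the \emph{Darboux transformation}.

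Put $g_{i,k}=(k\omega_i,\varpi_i)$. A seed has \emph{shape} $\n\in\Z^I$ if its cluster variables are of the form $X^{g_{i,k}}+\cdots$ with $i\in I$ and $k\in\{n_i-1,n_i\}$. The initial seed has shape $0$. Call $\n$ a \emph{Motzkin function} if the intervals $J_i=[(n_i-1)/m_i,\,n_i/m_i]$ and $J_j$ meet whenever $i$ and $j$ are adjacent in the Dynkin diagram. In type $A$ these are the Motzkin paths that label the clusters in \cite[\S5.4]{GSV}.

We can now state the main result.

\begin{theorem}\label{main}
{\rm(i)} For a simple datum, every Motzkin function is the shape of a seed of $\A$.

{\rm(ii)} For a simple datum, $\tau$ is induced by a sequence of mutations. In particular, $\tau(\A)=\A$.

{\rm(iii)} For every datum, $\A=\U=\K$.
\end{theorem}

\begin{proof}[Proof of {\rm(i)}]
Put $\gamma_{i,k}=(k\alpha_i,\beta_i)$, so that $\Lambda(\gamma_{i,k},g_{j,l})=r_i(l-k)\delta_{ij}$. In a seed of shape $\n$, the commutation relations can be read from leading terms, and they determine the exchange vectors. In the basis $g_{j,l}$, the exchange vector of $g_{i,n_i}$ is $\gamma_{i,n_i-1}$, and that of $g_{i,n_i-1}$ is $-\gamma_{i,n_i}$.

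Let $\n$ be a Motzkin function, let $i$ minimize $n_i/m_i$, and let $\n'$ be obtained by adding $1$ to $n_i$. Then $n_i/m_i\in J_j$ for all neighbors $j$ of $i$, so $\n'$ is a Motzkin function. Allowing rational second indices, we have
\[
\gamma_{i,n_i}=2g_{i,n_i}+\sum_{j\ne i}(\beta_i)_j\,g_{j,\,n_im_j/m_i}.
\]
Here $(\beta_i)_j\le0$, and for a neighbor $j$ the last vector is a convex combination of $g_{j,n_j-1}$ and $g_{j,n_j}$. So the positive part of $\gamma_{i,n_i}$ is $2g_{i,n_i}$, both in shape $\n$ and in shape $\n'$. The other exponent in the exchange binomial, $2g_{i,n_i}-\gamma_{i,n_i}$, is lower. Hence mutation turns $X^{g_{i,n_i\mp1}}+\cdots$ into $X^{g_{i,n_i\pm1}}+\cdots$. Thus $\n$ is the shape of a seed if and only if $\n'$ is. Repeating this step leads from both $\n$ and $0$ to $(Nm_i)_{i\in I}$, for any large $N$.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
The map $(\mu,\lambda)\mapsto(\mu+\iota\lambda,\lambda)$ preserves $\Lambda$ and takes $g_{i,k}$ to $g_{i,k+m_i}$. So a seed of shape $(m_i)_{i\in I}$ has the same commutation and exchange matrices as the initial one. It defines an automorphism $\sigma$ of $\A$ and of $\U=\K$, with $\sigma(X^{(\mu,\lambda)})=X^{(\mu+\iota\lambda,\lambda)}+\cdots$. By \eqref{X}, $\tau$ acts on leading terms in exactly the same way.

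Put $\phi=\tau^{-1}\sigma$. For dominant $\lambda$, let $\K_{\le\lambda}$ and $\K_{<\lambda}$ be the sums of $[R^{W_\nu},\nu]$ over $\nu\le\lambda$ and $\nu<\lambda$. Then $(\phi-1)\K_{\le\lambda}\subset\K_{<\lambda}$. In particular, $\phi$ fixes $\K_{\le0}=R^W$. We show by induction on $\lambda$ that $\phi$ fixes $\K_{\le\lambda}$.

Take a nonconstant $\chi\in R^W$ and write $\prod_{\nu\in W\lambda}(z-t_\nu(\chi))=\sum a_kz^k$ with $a_k\in R^W$. The operator $\Omega f=\sum a_kf\chi^k$ commutes with $\phi$. It multiplies the coefficient of $t_{\nu'}$ by $\prod_{\nu\in W\lambda}(t_{\nu'}(\chi)-t_\nu(\chi))$, which vanishes exactly when $\nu'\in W\lambda$. So $\Omega$ maps $\K_{\le\lambda}$ to $\K_{<\lambda}$ and is injective on $\K_{<\lambda}$. For $f\in\K_{\le\lambda}$ the induction hypothesis gives $\Omega(\phi-1)f=(\phi-1)\Omega f=0$. Hence $\phi f=f$, and $\tau=\sigma$.
\end{proof}

\subsection{}
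It remains to prove that $\U\subset\A$. We use induction on $|I|$, the case $I=\varnothing$ being trivial.

Let us first reduce to simple data. The decompositions of $V$ and $V^*$ into $W$-invariants and spans of irreducible components are compatible with the pairing. Enlarge $P$ and $M$ to the direct sums of their projections onto these summands. The algebras $\widetilde\A$ and $\widetilde\U=\widetilde\K$ of the enlarged datum are tensor products of its stable torus $\T_0$ and of the corresponding algebras of simple data. If (iii) holds for the latter, then
\[
\U\subset\widetilde\U=\widetilde\A=\T_0\A,
\]
because the cluster variables of $\A$ and $\widetilde\A$ agree up to stable factors. Discarding all monomials with exponents outside $\Gamma$ is a right $\T$-linear projection onto $\T$, and it maps $\T_0$ into $\A$. Hence $\U\subset\A$.

From now on the datum is simple. Let $\k[x]=\e\H_0\e$ be the polynomial ring in the $x_i$, and let $\m$ be its ideal generated by the $x_i$.

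\begin{lemma}\label{local}
For every $f\in\U$ there is $n$ such that $\m^nf\subset\A$.
\end{lemma}

\begin{proof}
Consider the ideal $\mathfrak a=\{a\in\k[x]:af\in\A\}$, and let $\mathfrak p$ be a prime ideal containing it. It suffices to show that $\mathfrak p$ contains all $x_j$.

Declare all $x_j$ stable. The mutable part of the exchange matrix becomes zero, so by (A3) a power of $\prod x_j$ lies in $\mathfrak a$. Hence $\mathfrak p$ contains some $x_l$.

Next declare $x_j$ and $y_j$ stable, for a single $j$. By the induction hypothesis, $y_j^nx_j^nf\in\A$ for some $n$. Multiplying by $\bar y_j^n$ and using \eqref{rel}, we get
\[
x_j^n\prod_{s=1}^n\bigl(x_j^2-q^{c_s}x^{2\varpi_j-\beta_j}\bigr)\in\mathfrak a
\]
for some $c_s\in\Q$. The monomial $x^{2\varpi_j-\beta_j}$ is divisible by $x_l$ for each neighbor $l$ of $j$. So $x_l\in\mathfrak p$ implies $x_j\in\mathfrak p$. The claim follows because the Dynkin diagram is connected.
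\end{proof}

The next two lemmas rely on one observation. For dominant $\lambda$ define $\lambda^\circ$ by $\lambda^\circ_i=\min(\lambda_i,1)$. Then $W_{\lambda^\circ}=W_\lambda$, so
\begin{equation}\label{fg}
D_uY^\lambda\e=D_uY^{\lambda^\circ}\e\,x^{\lambda-\lambda^\circ}.
\end{equation}
By \eqref{coset}, $\H_0\e$ is a finitely generated right $\k[x]$-module. Applying the anti-automorphism $D_w\mapsto D_{w^{-1}}$ of $\H_0$, we see that $\e\H_0$ is a finitely generated left $\k[x]$-module.

\begin{lemma}\label{finite}
There exist an integer $N$ and a finite set $E\subset\K$ such that $\K$ is spanned by $\k[x]\,E\,\tau^N(\k[x])$.
\end{lemma}

\begin{proof}
Put $|\mu|=\sum|\mu_i|$, and let $R_{\le d}$ be the span of the $e^\mu$ with $|\mu|\le d$. Choose an integer $d$ such that all $t_{\pm\varpi_i}$ lie both in $\H_0R_{\le d}$ and in $R_{\le d}\H_0$. Put $N=2d+1$.

Suppose that $|\mu_i|\ge Nm_i$ for some $i$. For one of $\lambda=\pm\varpi_i$ we have $|\mu-N\iota\lambda|\le|\mu|-N$, and then
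\[
e^\mu\doteq t_{-\lambda}\,e^{\mu-N\iota\lambda}\,\tau^N(t_\lambda)\in\H_0\,R_{\le|\mu|-1}\,\tau^N(\H_0).
\]
By induction on $|\mu|$, the algebra $\H=\H_0R$ is spanned by the sets $\H_0e^\mu\tau^N(\H_0)$ with $|\mu_i|<Nm_i$ for all $i$. It remains to multiply by $\e=\tau(\e)$ on both sides and to use the finite generation of $\e\H_0$ and $\H_0\e$.
\end{proof}

\begin{lemma}\label{unit}
Let $\J$ be a two-sided ideal of $\H$ that contains $\tau^k(\m^n)$ for some $n$ and all $k\in\Z$. Then $\e\in\J$.
\end{lemma}

\begin{proof}
Assume the contrary. By \eqref{coset} and \eqref{fg}, $D_w\e\in\J$ for all but finitely many $w$. Choose $w$ of maximal length such that the image $v$ of $D_w\e$ in $\H/\J$ is nonzero. For each $j\in I\cup\{0\}$, the product $D_jD_w$ is either $D_w$ or $D_{s_jw}$ with $s_jw$ longer. So $D_jv$ is either $v$ or $0$.

Let $\mu$ be the sum of the $\omega_j$ over those $j\in I$ for which $D_jv=0$, and put $v'=e^\mu v\ne0$. By \eqref{leib}, $D_jv'=v'$ for all $j\in I$. By the first formula in \eqref{tauD}, one of $D_0$ and $\tau(D_0)$ fixes $v$. By the second, $\tau^k(D_0)$ fixes $v'$ for some $k$. Thus $\tau^k(D_j)v'=v'$ for all $j\in I\cup\{0\}$.

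For dominant $\lambda\in\sum\Z\beta_i$, the element $x^\lambda=D_{w_0t_\lambda}$ is a product of the $D_j$. Hence $\tau^k(x^\lambda)v'=v'$. But $\tau^k(x^\lambda)\in\J$ for large $\lambda$, so $v'=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(iii)}]
By Theorem \ref{upper} and Lemma \ref{local}, $\m^nE\subset\A$ for some $n$. Since $\tau^N(\k[x])\subset\A$, Lemma \ref{finite} gives $\m^n\K\subset\A$. By (A4), also $\K\m^n\subset\A$. Hence $\K\m^{2n}\K\subset\A$, and by part (ii),
\[
\K\,\tau^k(\m^{2n})\,\K\subset\A\qquad\text{for all }k\in\Z .
\]
Let $\J$ be the ideal of $\H$ generated by all $\tau^k(\m^{2n})$. The last inclusion says that $\e\J\e\subset\A$. By Lemma \ref{unit}, $\e\in\J$, so $\e\J\e=\K$. Therefore $\A=\K$.
\end{proof}

\section{Coxeter--Toda lattices}

We now specialize $q^c\mapsto1$. In this section $R=\C[P]$ and $F$ is its field of fractions. Let $T$ and $T'$ be the tori with character lattices $P$ and $M$. The ring $R$ is free over $R^W$ \cite{St}, and the pairing $(p,p')\mapsto\e(pp')\in R^W$ is perfect \cite[\S1]{KL}.

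Let $\RR$ be the scheme over $T/W$ whose points with values in a $T/W$-scheme $Z$ are the $W$-equivariant maps $Z\times_{T/W}T\to T'$. It is the fixed locus of $W$ in a Weil restriction of $T'$ along a finite flat map. Hence it is affine and smooth over the smooth variety $T/W$. This is the usual Galois model for universal centralizers; compare \cite{BFM}, and \cite{GG} for the role of Demazure operators in the additive case.

\begin{theorem}\label{classical}
For every datum, the commutative cluster algebra $\A_\C$ of the seed \eqref{seed}, taken over $\C$ and with stable variables inverted, is isomorphic to the ring $\O(\RR)$ of regular functions on $\RR$.
\end{theorem}

\begin{proof}
Put $\K_1=\K\otimes_\k\C$. By Lemma \ref{basis}, comparison of leading terms shows that $\K_1$ embeds both into $F[M]$ and into the commutative torus $\T\otimes_\k\C$. By Theorem \ref{main}, its image in the latter is $\A_\C$.

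Since $\RR$ is flat over $T/W$, the ring $\widetilde\O=R\otimes_{R^W}\O(\RR)$ embeds into its generic fiber $F[M]$. It contains all $t_\lambda$, which are the components of the universal map to $T'$. It is stable under $W$ and under $D_i$, $i\in I$, acting on the first factor. Each simple affine root is $\widetilde W$-conjugate to a finite simple root, so $\widetilde\O$ is stable under $\H$. Therefore $\K_1=\e\H\cdot1\subset\e\widetilde\O=\O(\RR)$.

Conversely, by the construction of Weil restriction, $\O(\RR)$ is generated over $R^W$ by the coordinates of the elements $t_\lambda\in\widetilde\O$ in a basis of $R$ over $R^W$. Since the pairing is perfect, these coordinates have the form $\e(pt_\lambda)$ with $p\in R$. So they lie in $\K_1$.
\end{proof}

\begin{remark}
Take the Toda datum of $GL_n$. A point of $T/W$ is a monic polynomial $\mathsf P$ with nonzero roots $z_1,\dots,z_n$, and a point of $\RR$ over it is an invertible residue $\mathsf Q$ modulo $\mathsf P$. Thus $\RR=\RR_n$. By Lemma \ref{basis}(i) and $W$-invariance,
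\[
x_j=\sum_{|J|=j}\ \prod_{a\in J}\frac{z_a^{\,n-j}\mathsf Q(z_a)}{\prod_{b\notin J}(z_a-z_b)},
\]
and $y_j$ is the same sum with $n-j-1$ in place of $n-j$. By the Cauchy--Binet formula these are, up to sign, the Hankel determinants $\Delta_j^{(n-1)}$ and $\Delta_j^{(n-2)}$ of \cite{GSV}. So Theorems \ref{main} and \ref{classical} recover \cite[Theorem 5.1]{GSV}, up to normalization and the choice of initial cluster. The map $\tau$ corresponds to the shift of moments in \cite[\S6.2]{GSV}.
\end{remark}

\begin{remark}
For a simple datum, $\tau$ multiplies the coefficient of $t_\nu$ by a monomial that is nonconstant for $\nu\ne0$. So the $\tau$-invariants of $\A$ are exactly the characters $R^W$, for generic $q$ as well. They form a commuting family of Hamiltonians that are Laurent polynomials in every cluster. In rank one this family is generated by the relativistic Toda Hamiltonian $\chi_i$. The mutations between seeds of different shapes intertwine these Hamiltonians, and so play the role of quantum B\"acklund--Darboux transformations. We do not treat the identification of cluster charts with quotients of Coxeter double Bruhat cells; for this see \cite{W,Lin}.
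\end{remark}

\section{Coherent Satake category}

\subsection{}
Let $G$ be a connected reductive group with simply connected derived group and connected center, and take its Satake datum. Every simply connected simple group is the derived group of such a $G$. Let $\P_G$ be the category of $G(\C[[t]])\rtimes\mathbb G_m$-equivariant perverse coherent sheaves on the affine Grassmannian $\Gr_G$, with convolution $*$. As in \cite[\S2]{CW}, $\mathbb G_m$ is the fourfold cover of loop rotation, and cohomological degrees are half-integral on components with odd-dimensional orbits. So $K_0(\P_G)$ is an algebra over $\Z[q^{\pm1/4}]$.

The category $\P_G$ has finite length. Up to grading shift, its simple objects are the extensions $\P_{\lambda,\mu}$ of irreducible equivariant vector bundles on the orbits $\Gr^\lambda$. Here $\lambda$ is dominant and $\mu$ is a dominant weight of the Levi subgroup centralizing $\lambda$. The object $\P_{\lambda,0}$ is the shifted structure sheaf of the orbit closure \cite{BFM,CW}.

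Localization at torus fixed points identifies the equivariant $K$-theory of $\Gr_G$, with scalars extended to $\k$, with the ring $\K$ (see \cite{KK}, and \cite[\S3]{FT}, \cite{Ka} for the spherical algebra). The structure sheaf of the closure of $\Gr^\lambda$ goes to $x^\lambda$. A sheaf supported on this closure has leading term $px^\lambda$, where $p$ is the character of its fiber at the fixed point $\lambda$. Let the cohomological shift by $1/2$ act as $\sqrt{-1}$. Then $\k\otimes K_0(\P_G)=\K$, and, up to a power of $q^{1/4}$,
\begin{equation}\label{lead}
[\P_{\lambda,\mu}]=\epsilon(\lambda)\,p_{\lambda,\mu}\,x^\lambda+\cdots,
\end{equation}
where $p_{\lambda,\mu}$ is the irreducible character of the Levi subgroup with highest weight $\mu$. A simple object is \emph{real} if its square is simple.

\begin{theorem}\label{satake}
The ring $K_0(\P_G)$ is the quantum cluster algebra of the seed \eqref{seed} over $\Z[q^{\pm1/4}]$. Every cluster monomial is the class of a real simple object, and every exchange relation comes from a short exact sequence.

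Up to shifts and stable factors, all $[\P_{\varpi_i,k\omega_i}]$, $k\in\Z$, are cluster variables. Those with $k\in\{-1,0\}$ form the initial cluster, and those with $k\in\{0,1\}$ form another cluster.
\end{theorem}

\subsection{}
Cautis and Williams \cite{CW} proved that $\P_G$ is rigid and has renormalized $r$-matrices, which are nonzero maps $\mathbf r_{\F,\G}:\F*\G\to\G*\F$ of certain degrees $d(\F,\G)$. They showed that the theory of \cite{KKKO1,KKKO2} applies in this setting; see \cite[\S\S4--5]{CW} and the summary in \cite[Appendix A]{CV}. We need the following facts, for simple $\F$ and $\G$ with $\F$ real.

(R1) The image $\G'$ of $\mathbf r_{\F,\G}$ is simple, determines $\G$, and satisfies $d(\F,\G')=d(\F,\G)$. Every composition factor $\mathcal S$ of the kernel or cokernel satisfies $d(\F,\mathcal S)<d(\F,\G)$. The same holds with the order of all factors and arguments reversed.

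(R2) $d(\F,\G)+d(\G,\F)\ge0$. In case of equality, $\F*\G$ is simple and $\mathbf r_{\F,\G}$ is an isomorphism.

Call $z\in\K$ \emph{simple} (or \emph{real simple}) if it is a unit multiple of the class of such an object. The next lemma is \cite[Theorem 4.1.3]{KKKO2}; we include the argument.

\begin{lemma}\label{eigen}
Let $z$ be real simple. Each eigenspace $\{f\in\K:zf=q^cfz\}$ is spanned by simple elements, and the product of $z$ with any simple element of this eigenspace is simple.
\end{lemma}

\begin{proof}
Let $z\doteq[\F]$, and normalize $d$ so that a map of degree $d$ contributes $q^d$ to classes. Expand $f$ in the basis of simple objects, and choose $\G$ in this expansion with $d(\F,\G)$ maximal. By (R1), comparison of the coefficients of $\G'$ in $zf=q^cfz$ gives $d(\F,\G)=c$. In the same way, the maximum of $d(\G,\F)$ is $-c$. By (R2), every $\G$ in the expansion has $d(\F,\G)=c=-d(\G,\F)$, and both claims follow.
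\end{proof}

\begin{lemma}\label{free}
Let $Z$ be a subset of a cluster that contains the stable variables and consists of real simple elements. Let $\k\la Z\ra$ be the algebra generated by $Z$ and the inverses of the stable variables. Suppose that $0\ne z\in\K$, and that $\k\la Z\ra z$ is a sum of common eigenspaces in $\K$ of the conjugations by elements of $Z$. Then $z$ is simple.
\end{lemma}

\begin{proof}
By Lemma \ref{eigen}, the module $\k\la Z\ra z$ is spanned by simple elements, and multiplication by monomials in $Z$ keeps them simple. Call two of them equivalent if they differ by a Laurent monomial in $Z$. Each equivalence class spans a direct summand. The module is free of rank one over a domain, so there is only one class.

Thus all these simple elements are Laurent monomial multiples of $pz$, for a single $p\in\k\la Z\ra$. Since $z$ lies in their span, $p$ is invertible in the quantum torus generated by $Z$, and hence is a monomial. So the module is spanned by simple elements that are monomial multiples of $z$, and $z$ must be one of them.
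\end{proof}

\begin{proof}[Proof of Theorem \ref{satake}]
The stable variables are classes of invertible objects. The $x_i$ are real simple, because $x_i^2=x^{2\varpi_i}$. Let $Z$ consist of all these elements. A common eigenvector for $Z$ in $\K=\U$ involves a single $L^\mu$, so by (A5) it has no negative powers of the $x_j$. Hence $\k\la Z\ra y_i^n$ is a sum of common eigenspaces. Lemma \ref{free} for $n=1,2$ shows that $y_i$ is real simple.

Now suppose that all variables of some cluster are real simple, and let $Z$ be this cluster without a mutable variable $X_k$. Since $\Lambda$ is nondegenerate, the exponents of a common eigenvector $f\in\U$ for $Z$ lie on a line parallel to $b_k$. Its degree in $X_k$ is determined by conjugation by $X^{b_k}$, which is a Laurent monomial in $Z$. Suppose that this degree is $-n<0$. By (A2), $f=p\bar X_k^n$ with $p$ Laurent in $Z$.

For mutable $j\ne k$ the vector $b_j$ is not parallel to $b_k$. So by (A5), $f$ has no negative powers of $X_j$. Neither has $p$, because the lowest degree of $\bar X_k^n$ in $X_j$ is zero. Hence $\k\la Z\ra\bar X_k^n$ is a sum of common eigenspaces, and Lemma \ref{free} shows that $\bar X_k$ is real simple.

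By induction, all cluster variables are real simple. By Lemma \ref{eigen}, so are all cluster monomials.

It remains to control the units. By \eqref{X} and \eqref{lead}, the initial variables are exactly classes of simple objects. Suppose that this holds for some cluster, and write $\bar X_k=c\,[\G]$ with $\G$ simple and $c$ a unit. Then $X_k\bar X_k$ is the sum of the classes of two simple objects, while $X_k[\G]$ is the class of an object. So $c$ is a power of $q^{1/4}$, and $\bar X_k$ is the class of a simple object. The convolution representing $X_k\bar X_k$ has length two, which gives the short exact sequence.

Thus $K_0(\P_G)$ contains the cluster algebra over $\Z[q^{\pm1/4}]$. By Theorem \ref{main}, the two rings become equal after the free base change to $\k$. Hence they are equal.

Finally, $(1,\dots,1)$ is a Motzkin function, and so is $n_j=\lceil km_j/m_i\rceil$ for any $i$ and $k$. The last assertions follow from \eqref{lead} and Theorem \ref{main}(i), applied to each simple component.
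\end{proof}

\begin{remark}
The conjecture of \cite{CW} is also stated for $G^{sc}(\C[[t]])$-equivariant sheaves on the Grassmannian of the adjoint group $G^{ad}$; see \cite{Du}. This form follows by specialization. Choose $G$ with derived group $G^{sc}$. Each reduced component of $\Gr_G$ maps isomorphically onto a component of $\Gr_{G^{ad}}$. Pushing forward and restricting the equivariance is an exact functor. It sends simple objects to simple objects and reaches all of them. Two simple objects have the same image exactly when they differ by a shift and a stable monomial. On Grothendieck groups, the functor therefore sets $q^{1/4}$ and the stable variables equal to $1$. By \eqref{lead}, the result is the coefficient-free cluster algebra of \eqref{B} with $C^*=C^T$, and its cluster monomials are classes of simple objects.
\end{remark}

\end{document}
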